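\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qb}{\bar{\mathbf{Q}}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\hf}{\tfrac12}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
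\newcommand{\Sel}{\mathrm{Sel}}

\title{On the Katz $p$-adic $L$-functions of all CM types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a CM field of degree $2d$ and $p$ an odd prime that splits completely in $K$. Each of the $2^d$ CM types of $K$ has its own Katz $p$-adic $L$-function. We prove that on every anticyclotomic family of self-dual characters these functions are, up to constants and group elements, the Coleman images of a single element in the $d$-th exterior power of Iwasawa cohomology, taken over the fraction field. In particular their ratios are the principal minors of one skew-symmetric matrix. We deduce formulas for their values at central points outside the range of interpolation, including a formula of Rubin's type in higher rank. The first step is Rubin's formula for an arbitrary CM field: the value at a central point adjacent to the range of interpolation is the square of the logarithm of a rational point, and it is nonzero exactly in analytic rank one.
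\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a CM field, $F$ its maximal totally real subfield, and $d=[F:\Q]$. Let $p$ be an odd prime, unramified in $F$, such that every prime of $F$ above $p$ splits in $K$. For each $p$-ordinary CM type $\Sigma$, Katz \cite{Ka78} and Hida--Tilouine \cite{HT} constructed a $p$-adic $L$-function $\cL_\Sigma$. When $d=1$ it interpolates the Bernoulli--Hurwitz numbers, and elliptic units account for its values outside the range of interpolation. They give the $p$-adic Kronecker limit formulas \cite{Ka76}, Yager's theorem \cite{Ya} and Rubin's formula \cite{Ru}; see also \cite{SV}. Zhao \cite{Zh} recently obtained the first limit formula without elliptic units, and raised the question of limit formulas for general CM fields.

For $d>1$ no substitute for elliptic units is known, and there are many CM types. Each $\cL_\Sigma$ is built from its own abelian variety, and the ranges of interpolation are disjoint. The conjectures of Kato \cite{Kato} and Perrin-Riou \cite{PR} predict nevertheless that all the $\cL_\Sigma$ have one cohomological source. For CM fields this expectation has been formulated as a reciprocity conjecture for the conjectural Rubin--Stark elements \cite{Bu,BS}. In this article we construct such a source along the self-dual characters, and use it to prove limit formulas at the centre of the functional equation.

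A unitary Hecke character $\lambda$ of $K$ is \emph{self-dual} if its restriction to $\A_F^\times$ is the quadratic character of $K/F$. Its archimedean component is then
\[
z\longmapsto\prod_{\sigma\in\Sigma}(z_\sigma/|z_\sigma|)^{2\kappa_\sigma+1}
\]
for a unique CM type $\Sigma$ and $\kappa\in\Z_{\ge0}^\Sigma$. We say that $\lambda$ has \emph{type $(\Sigma,\kappa)$}, or \emph{type $\Sigma$} if $\kappa=0$. Let $\hat\lambda$ be the $p$-adic avatar of $\lambda|\cdot|^{1/2}$, and let $\Gamma\simeq\Z_p^d$ be the Galois group of the anticyclotomic $\Z_p^d$-extension of $K$. A \emph{family} is a set $\cX=\hat\lambda_0\cdot\Hom(\Gamma,\C_p^\times)$ with $\lambda_0$ self-dual. Elements of $R=\cO_{\C_p}[[\Gamma]][1/p]$ are functions on $\cX$, and the restriction of $\cL_\Sigma$ to $\cX$ is one of them. A \emph{monomial} is an element of $\C_p^\times\cdot\Gamma\subset R^\times$. We write $f\doteq g$ if $f=ug$ for a monomial $u$.

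\subsection{Main results}

For a CM type $\Psi$ and a subset $J\subseteq\bar\Psi$, put $\Psi^J=(\Psi\setminus\bar J)\cup J$, and write $\Psi^\tau$ when $J=\{\tau\}$. Let $V(\lambda)$ be the Galois character $\hat\lambda\circ c$. If $\lambda$ has type $\Psi$, there is an abelian variety $B/K$ with CM by a field $N\subset\Qb$ such that $V_pB\otimes_{N\otimes\Q_p}\C_p\simeq V(\lambda)$. For each $\tau\in\bar\Psi$, let $\omega_\tau$ be a nonzero invariant differential on $B\otimes_{K,\tau}\Qb$ on which $N$ acts through $N\subset\Qb$. Denote by $\Omega_\Sigma\in(\C_p^\times)^\Sigma$ the $p$-adic CM period of Katz.

\begin{lthm}[Theorem \ref{thm:rubin}]\label{thm:A}
Suppose that $\Psi$ and $\Sigma=\Psi^\tau$ are both $p$-ordinary, and let $\lambda$ be self-dual of type $\Psi$. There is a point $Q\in B(K)_\Q\otimes_N\Qb$ such that
\[
\cL_\Sigma(\lambda)=\Omega_\Sigma^{\Sigma-2\tau}\cdot\log_{\omega_\tau}(Q)^2 .
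\]
This value is nonzero if and only if $L(s,\lambda)$ has a simple zero at $s=\hf$.
\end{lthm}

\begin{rem}
For $d=1$ this is due to Rubin \cite{Ru} and Bertolini--Darmon--Prasanna \cite{BDP}; see \cite{LVW} for higher weights. Burungale and Disegni \cite[\S1.2]{BD} conjectured that if $\delta=|\Sigma\setminus\Psi|$ is at most the analytic rank $r$, then $\cL_\Sigma$ has cyclotomic order of vanishing $r-\delta$ at $\lambda$, with a $p$-adic regulator as leading term. Theorem \ref{thm:A} is the case $r=\delta=1$, which they proposed to treat in a sequel. They single out $\delta\ge2$ as the new feature of the case $d>1$, and our next two theorems address it.
\end{rem}

Suppose now that $p$ splits completely in $K$, so that all $2^d$ CM types are $p$-ordinary. Let $\bH$ be the Iwasawa cohomology of the characters $V(\lambda)$ along $\cX$, and let $\cQ$ be the fraction field of $R$. Each embedding $\sigma$ of $K$ gives a Coleman map $\Col_\sigma:\bH\to\cQ$, recalled in \S\ref{subsec:coleman}. Put $\Col_\Sigma=\bigwedge_{\sigma\in\Sigma}\Col_\sigma$.

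\begin{lthm}[Theorem \ref{thm:zeta}]\label{thm:B}
For every family $\cX$ there is an element $\mathbf z\in\cQ\otimes\bigwedge^d\bH$ such that
\[
\Col_\Sigma(\mathbf z)\doteq\cL_\Sigma\qquad\text{for all CM types }\Sigma .
\]
If $\cL_\Psi\ne0$ on $\cX$, there is a skew-symmetric matrix $\mathbf a$ over $\cQ$, indexed by $\bar\Psi$, whose principal minors satisfy
\[
\cL_{\Psi^J}\doteq\cL_\Psi\cdot\det(\mathbf a_J)\qquad\text{for all }J\subseteq\bar\Psi .
\]
\end{lthm}

\begin{rem}
Exactly $2^{d-1}$ of the functions are nonzero on $\cX$. For $d\ge4$ the theorem gives algebraic relations among them in which no cohomology appears. Label four elements of $\bar\Psi$ by $1,2,3,4$, and let $\cL_J$ be $\cL_{\Psi^J}$ multiplied by a suitable monomial. Expanding the Pfaffian of a $4\times4$ matrix, we get
\[
\sqrt{\cL_\emptyset\cL_{1234}}\pm\sqrt{\cL_{12}\cL_{34}}\pm\sqrt{\cL_{13}\cL_{24}}\pm\sqrt{\cL_{14}\cL_{23}}=0 .
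\]
\end{rem}

Let $\lambda\in\cX$ have type $\Psi$, and let $\Sel(\lambda)=H^1_f(K,V(\lambda))$. It carries a Bloch--Kato logarithm $\log_\tau$ for each $\tau\in\bar\Psi$, and an anticyclotomic height pairing $h$ with values in $\fm/\fm^2$, where $\fm$ is the maximal ideal of $\cX$ at $\lambda$. We consider the following analogue of Leopoldt's condition:
\begin{equation}\label{eq:inj}
(\log_\tau)_{\tau\in\bar\Psi}:\Sel(\lambda)\longrightarrow\C_p^d\quad\text{is injective.}
\end{equation}
Below, $E_\Sigma(\lambda)$ is the nonzero Euler factor \eqref{eq:E}.

\begin{lthm}[Theorem \ref{thm:values}]\label{thm:C}
Fix $\cX$ and $\Psi$. There are monomials $U_\Sigma$ such that the following holds for every $\lambda\in\cX$ of type $\Psi$ satisfying \eqref{eq:inj}. Let $y_1,\dots,y_r$ be a basis of $\Sel(\lambda)$, and let $\Sigma=\Psi^J$.
\begin{enumerate}
\item[(i)] The function $\cL_\Sigma$ vanishes at $\lambda$ to order at least $r-|J|$ along $\cX$.
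\item[(ii)] There is a number $C(\lambda)\in\C_p$ such that
\[
\cL_\Sigma(\lambda)=U_\Sigma(\lambda)E_\Sigma(\lambda)\,C(\lambda)\,\det(\log_\tau y_i)_{\tau\in J,\,i\le r}^{\,2}
\]
for every $J$ with $|J|=r$, and such that
\[
\cL_\Psi\equiv U_\Psi(\lambda)E_\Psi(\lambda)\,C(\lambda)\,\det\big(h(y_i,y_j)\big)\pmod{\fm^{r+1}} .
\]
\item[(iii)] If $r=0$, then for every $J$,
\[
\cL_\Sigma(\lambda)=U_\Sigma(\lambda)E_\Sigma(\lambda)\,L(\hf,\lambda)\,\det\big(A(\lambda)_J\big),
\]
where $A(\lambda)$ is the skew-symmetric matrix of logarithms of global classes defined in \eqref{eq:Amatrix}.
\end{enumerate}
\end{lthm}

\begin{rem}
On the characters of type $\Psi$ each $U_\Sigma$ is constant up to roots of unity, so it plays the part of a period. We identify it with a CM period only in the situation of Theorem \ref{thm:A}. We do not prove that $\mathbf z$ is integral, nor that $C(\lambda)\ne0$ in general. Characters of finite order lie in no self-dual family, so the $p$-adic Stark conjecture and Gross's factorization for CM fields are not addressed here.
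\end{rem}

The proof of Theorem \ref{thm:A} follows the plan of \cite{BDP}, which was carried over to CM fields for $p$-adic heights in \cite{BD}. One pairs $\lambda$ with an auxiliary character to form a Rankin--Selberg $L$-function. We then apply the $p$-adic Waldspurger formula of Liu--Zhang--Zhang \cite{LZZ}. The new observation is that a single Heegner point has $d$ logarithms, which compute the $d$ functions $\cL_{\Psi^\tau}$ at once. By global duality the same logarithms compute $d$ Pl\"ucker coordinates of the image of global cohomology. Every family contains a dense set of characters of each type, so these comparisons can be chained together around the cube of CM types.

\subsection{Organization}
In \S\ref{sec:katz} we recall the Katz measures. In \S\ref{sec:heegner} we compare them with Heegner points, keeping track of the dependence on the character, and in \S\ref{sec:rubin} we prove Theorem \ref{thm:A}. After some linear algebra in \S\ref{sec:linear}, we prove Theorems \ref{thm:B} and \ref{thm:C} in \S\S\ref{sec:zeta}--\ref{sec:values}.

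\subsection{Notation}
Fix embeddings of $\Qb$ into $\C$ and $\C_p$, and a compatible isomorphism $\iota:\C_p\simeq\C$, by which we identify the two fields. Put $I=\Hom(K,\Qb)$, let $c$ be the complex conjugation of $K$, and write $\bar\sigma=\sigma\circ c$. We extend each $\sigma\in I$ once and for all to an embedding $\bar K\to\C_p$. For a $p$-ordinary type $\Sigma$, let $\Sigma_p$ be the set of primes it induces. Galois cohomology of a $p$-adic character is formed over a finite extension of $\Q_p$ and then tensored with $\C_p$. Global $L$-functions have no archimedean factors, and $\epsilon(\lambda)$ is the root number.

\subsection{Conventions on Hecke characters}
Reciprocity maps send uniformizers to geometric Frobenius elements, and the cyclotomic character has Hodge--Tate weight $1$. Thus $V(\lambda)^*(1)=\hat\lambda$. If $\lambda$ has type $\Psi$, then $V(\lambda)$ has weight $0$ at $\Psi$ and weight $1$ at $\bar\Psi$. We write $\lambda\in\cX$ and $\cL_\Sigma(\lambda)$ for $\hat\lambda\in\cX$ and $\cL_\Sigma(\hat\lambda)$.

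A Hecke character is \emph{anticyclotomic} if it is trivial on $\A_F^\times$. Through $z\mapsto z/z^c$ it is a character of $T(F)\backslash T(\A_F)$, where $T$ is the norm one torus. The group $\Gamma$ is the maximal torsion-free quotient of $T(F)\backslash T(\A_{F,f})/T^p$, where $T^p$ is the maximal compact subgroup away from $p$. Characters of $\Gamma$ are therefore unramified outside $p$ and trivial at every finite nonsplit place.

The characters of type $\Psi$ in $\cX$ form a coset of the group of finite order characters of $\Gamma$; they exist by Lemma \ref{lem:sign}. A property holds for \emph{generic} $\lambda$ of type $\Psi$ if it holds outside the zeros of a nonzero element of $R$. Since $R$ is a domain and a measure is determined by its finite order twists, an element of $R$ that vanishes at generic $\lambda$ of type $\Psi$ is zero.

\section{The Katz measures on a self-dual family}\label{sec:katz}

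\subsection{Root numbers}

\begin{lem}\label{lem:sign}
\begin{enumerate}
\item[(i)] For $\sigma\in I$ there is an anticyclotomic Hecke character $\xi_\sigma$, with archimedean component $z_\sigma/\bar z_\sigma$, whose avatar factors through $\Gamma$. Hence every family contains characters of every type.
\item[(ii)] If $\lambda_1,\lambda_2$ lie in the same family and have types $(\Sigma_1,\kappa_1)$, $(\Sigma_2,\kappa_2)$, then $\epsilon(\lambda_1)=(-1)^{|\Sigma_1\setminus\Sigma_2|}\epsilon(\lambda_2)$.
\item[(iii)] For every self-dual $\lambda$ there is an anticyclotomic $\chi_0$ of finite order with $\epsilon(\lambda\chi_0^{-2})=-\epsilon(\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
A small open subgroup of $T(F\otimes\Q_p)$ embeds in $\Gamma$ with finite index. Extend its character $t\mapsto\sigma(t)$ to $\Gamma$. The extension is locally algebraic, so it is the avatar of a Hecke character. This gives (i).

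We compute root numbers with an additive character of $\A_K$ trivial on $K+\A_F$. A split place of $F$ then contributes $1$. At an archimedean place the factor of $(z/|z|)^m$, for odd $m$, is a fixed sign times the sign of $m$. At an inert place it is a fixed sign times $(-1)^a$, where $a$ is the conductor exponent \cite[Propositions 2.1 and 3.1]{GGP}. Two characters in one family agree at all finite nonsplit places, and (ii) follows.

For (iii), choose an inert place $v$ at which $\lambda$ is unramified and whose residue field $k_v$ satisfies $|k_v|+1>2|\mu(K)|$. The cyclic group $T(k_v)/\mu(K)$ has a character with nontrivial square. Regard it as a character of the maximal compact subgroup of $T(\A_F)$, trivial away from $v$. That subgroup meets $T(F)$ in $\mu(K)$, so the character extends to a character $\chi_0$ of $T(F)\backslash T(\A_F)$. Twisting by $\chi_0^{-2}$ changes the conductor exponent at $v$ from $0$ to $1$, and changes no other nonsplit component.
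\end{proof}

We call a CM type \emph{even} or \emph{odd} for $\cX$ according as the characters of that type in $\cX$ have root number $+1$ or $-1$. The types $\Psi$ and $\Psi^\tau$ have opposite parity.

\subsection{Interpolation}
Fix additive characters of level zero of the completions of $F$ above $p$. For a unitary character $\mu$ of such a completion, and a $p$-ordinary type $\Sigma$, put
\begin{equation}\label{eq:E}
e(\mu)=\frac{\varepsilon(\hf,\mu)}{L(\hf,\mu)^2},\qquad
\gamma(\mu)=\varepsilon(\hf,\mu)\frac{L(\hf,\mu^{-1})}{L(\hf,\mu)},\qquad
E_\Sigma(\lambda)=\prod_{w\in\Sigma_p}e(\lambda_{\bar w}).
\end{equation}
These numbers are finite and nonzero. If $\tau$ induces a prime of degree one, we write $\lambda_\tau$ for the component of $\lambda$ at that prime. From $\lambda_{\bar\tau}=\lambda_\tau^{-1}$ and $\varepsilon(\hf,\mu)\varepsilon(\hf,\mu^{-1})=\mu(-1)$ we obtain
\begin{equation}\label{eq:Eratio}
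E_{\Psi^\tau}(\lambda)=\lambda_\tau(-1)\,\gamma(\lambda_{\bar\tau})^2\,E_\Psi(\lambda).
\end{equation}

All characters in $\cX$ have the same prime-to-$p$ conductor. By $\cL_\Sigma\in R$ we mean the restriction to $\cX$ of the Katz measure of that tame level, normalized as in \cite{Hs}.

\begin{prop}\label{prop:katz}
Let $\Sigma$ be $p$-ordinary. There are a monomial $u$ and $b\in(\C_p^\times)^\Sigma$ such that, for all $\lambda\in\cX$ of type $(\Sigma,\kappa)$,
\begin{equation}\label{eq:katz}
\cL_\Sigma(\lambda)=u(\lambda)\,b^\kappa\prod_{\sigma\in\Sigma}\kappa_\sigma!\cdot E_\Sigma(\lambda)L(\hf,\lambda)\ \in\ \Omega_\Sigma^{\Sigma+2\kappa}\,\Qb .
\end{equation}
Moreover $\cL_\Sigma\ne0$ if and only if $\Sigma$ is even.
\end{prop}

\begin{proof}
This is the interpolation formula of \cite{Ka78,HT}, in the form given in the introduction of \cite{Hs}, applied to $\lambda|\cdot|^{1/2}$. The period factors there are a constant times a $\kappa$-th power. The factors at the split primes of the tame conductor are $\varepsilon$-factors of unramified twists of fixed ramified characters, hence monomials. At $w\in\Sigma_p$, the modified Euler factor and the two omitted Euler factors combine to $e(\lambda_{\bar w})$, up to a constant and the value of $\lambda_w$ at a fixed element. That value is a monomial times a $\kappa$-th power. This gives \eqref{eq:katz}.

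If $\Sigma$ is odd, all these values vanish. If $\Sigma$ is even, the $\mu$-invariant of $\cL_\Sigma$ is finite by Hsieh's theorem \cite[Theorem A]{Hs}, which extends work of Hida \cite{Hi}.
\end{proof}

\section{Comparison with Heegner points}\label{sec:heegner}

\subsection{Setup}\label{subsec:setup}
Fix a $p$-ordinary type $\Psi$ and a self-dual $\lambda$ of type $\Psi$ with $\epsilon(\lambda)=-1$. Choose $\chi_0$ as in Lemma \ref{lem:sign}(iii), and put
\[
\psi=\lambda\chi_0^{-1},\qquad\lambda'=\psi\chi_0^{-1}.
\]
Both are self-dual of type $\Psi$, and $\epsilon(\lambda')=+1$. The automorphic induction of $\psi$ to $\mathrm{GL}_2/F$ is cuspidal, of parallel weight two and trivial central character. Its Rankin--Selberg $L$-function against an anticyclotomic $\chi$ is $L(s,\psi\chi)L(s,\psi\chi^{-1})$, which has sign $-1$ for $\chi=\chi_0$.

Call a Hecke character $\chi$ \emph{admissible} if its avatar is $\chi_0^{\pm1}$ times a character of $\Gamma$. All admissible characters give the same local Rankin--Selberg signs at the finite places. These signs define a totally definite incoherent quaternion algebra $\mathbb B$ with an embedding of $\A_K$. Let $X/F$ be its Shimura curve, with Hecke action $T_g$. As in \cite[\S1.2]{YZZ}, the form attached to $\psi$ gives an abelian variety $A/F$ with real multiplication by a field $M\subset\Qb$, and its transfer to $\mathbb B^\times$ is realized on $\pi=\Hom^0(X,A)\otimes_M\Qb$. We identify $A$ with its dual by a polarization. The restriction of $V_A=V_pA\otimes_{M\otimes\Q_p}\C_p$ to $G_K$ is $\hat\psi\oplus V(\psi)$.

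Let $Y^\pm\subset X(\bar K)$ be the set of points fixed by $K^\times$ at which $T_t$ acts on the tangent space by $(t/t^c)^{\pm1}$. The finite ideles of $K$ act transitively on each set. Fix $y\in Y^+$ and $j\in\mathbb B_f^\times$ with $jt=t^cj$, so that $T_jy\in Y^-$. For admissible $\chi$ of finite order and $f\in\pi$, put
\[
P_\chi(f)=\int f(T_ty)\otimes\chi(t)\,dt\ \in\ A(K^{\rm ab})_\Q\otimes_M\Qb,
\]
where the integral is over $K^\times\A_{F,f}^\times\backslash\A_{K,f}^\times$ with volume one. Substituting $t^c$ for $t$ gives
\begin{equation}\label{eq:minus}
\int f(T_tT_jy)\otimes\chi^{-1}(t)\,dt=P_\chi(f\circ T_j).
\end{equation}

By the theorem of Tunnell and Saito \cite[Theorem 1.3]{YZZ}, the space $\Hom_{\A_{K,f}^\times}(\pi\otimes\chi,\Qb)$ is a line. Let $\ell_\chi$ be a generator. Then $P_\chi(f)$ is $\ell_\chi(f)$ times a fixed point. Let $\alpha_\chi(f_1,f_2)\in\Qb$ be the product of the normalized local toric integrals of matrix coefficients; it is a nonzero multiple of $\ell_\chi(f_1)\ell_{\chi^{-1}}(f_2)$. Hence
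\[
\beta_\chi(f)=\alpha_\chi(f,f\circ T_j^{-1})
\]
is a nonzero multiple of $\ell_\chi(f)^2$.

For $\tau\in\bar\Psi$, let $\log^A_\tau$ be the $\Qb$-linear extension of the logarithm of $A$ along $\tau:\bar K\to\C_p$, taken with respect to a fixed nonzero algebraic differential on which $M$ acts through $M\subset\Qb$.

\begin{lem}\label{lem:kummer}
The Kummer class of $P_\chi(f)$ lies in $H^1_f(K,\hat\psi\chi^{-1})\oplus\Sel(\psi\chi)$. For $\tau\in\bar\Psi$, the number $\log_\tau^AP_\chi(f)$ depends only on the second component, which we denote by $\kappa_\chi(f)$.
\end{lem}

\begin{proof}
Write $y=[z_0,1]$ in a complex uniformization. The action of $T_t$ on the tangent space at $y$ is inverse to that of $t$ at $z_0$, while the Hodge cocharacter acts at $z_0$ with weight one. So Shimura's reciprocity law says that the Artin symbol of an idele $s$ acts on $Y^+$ as $T_s^{-1}$, modulo the centre. It therefore multiplies $P_\chi(f)$ by $\chi(s)$. The Kummer class thus has coefficients in $V_A\otimes\chi^{-1}=\hat\psi\chi^{-1}\oplus V(\psi\chi)$. The first summand has Hodge--Tate weight $0$ at $\tau$, and so contributes nothing to the tangent space there.
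\end{proof}

\subsection{The $p$-adic Waldspurger formula}
Let $\tau\in\bar\Psi$ induce a prime $\fP$ of degree one, so that $\Sigma=\Psi^\tau$ is again $p$-ordinary. An admissible $\chi$ has \emph{weight $k$} if its archimedean component is $(z_\tau/\bar z_\tau)^k$. Fix a positive power $\xi$ of $\xi_\tau$ that is unramified at all finite places, and put
\[
e_\tau(\chi)=e\big((\psi\chi)_{\bar\fP}\big)\,e\big((\psi\chi^{-1})_{\fP}\big).
\]

\begin{prop}[Liu--Zhang--Zhang]\label{prop:lzz}
There is a function $\cM_\tau$ on the admissible characters of weight $k\ge0$ with the following properties.
\begin{enumerate}
\item[(i)] For each $\chi$, the map $n\mapsto\cM_\tau(\chi\xi^n)$ is $p$-adically continuous on $\Z_{\ge0}$.
\item[(ii)] There are $a,b,\theta\in\C_p^\times$ such that, for all $\chi$ of weight $k\ge1$,
\[
\cM_\tau(\chi)=a\,b^k\,k!\,(k-1)!\;e_\tau(\chi)L(\hf,\psi\chi)L(\hf,\psi\chi^{-1})\ \in\ \theta^k\,\Qb .
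\]
\item[(iii)] There is a finite idele $t_\tau$ such that, for all $\chi$ of weight $0$ and all $f\in\pi$,
\[
\big(\log_\tau^AP_\chi(f)\big)^2=\chi(t_\tau)^{-1}\,e_\tau(\chi)^{-1}\,\cM_\tau(\chi)\,\beta_\chi(f).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We apply the two main theorems of \cite[\S\S1.2--1.3]{LZZ} to the subfield $\tau(K)\subset\C_p$. They impose no condition on ramification. For the $p$-adic Petersson pairing we take the algebraic pairing used in $\alpha_\chi$, and for the abstract conjugation $Y^+\to Y^-$ we take the complex conjugation $y\mapsto\bar y$ induced by $\iota\circ\tau$. The first theorem gives a rigid analytic function $\cM_\tau$, whence (i). Its value in weight $k\ge1$ is
\[
a_0\cdot\Omega_\iota(\chi)\cdot e_\tau(\chi)L(\hf,\psi\chi)L(\hf,\psi\chi^{-1}),
\]
with $a_0\ne0$ independent of $\chi$. The factor at $p$ in \cite{LZZ} is $\varepsilon/L^2$ for the local representation twisted by $\chi_{\bar\fP}$. It equals $e_\tau(\chi)$, because that twist is the principal series of $(\psi\chi)_{\bar\fP}$ and $(\psi\chi^{-1})_\fP$.

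By definition, the period ratio $\Omega_\iota(\chi)$ is a product of two terms. The first is the Petersson pairing of the $(k-1)$-st Shimura--Maass derivatives of two fixed forms of weight two. On the $m$-th derivative of such a form, the lowering operator gives a fixed constant times $m(m+1)$ times the $(m-1)$-st derivative. So this term is $k!\,(k-1)!$ times a constant times a $k$-th power. The second term compares two trivializations of the $k$-th power of the tensor product of the tangent lines at $y$ and $\bar y$. One comes from the hyperbolic metric and the other from the Lubin--Tate differentials, so it is a $k$-th power. This proves the equality in (ii).

Let $\theta^{-1}$ be the value of the Lubin--Tate differentials on a pair of nonzero algebraic tangent vectors at $y$ and $\bar y$. The formula of \cite{LZZ} holds for every isomorphism $\iota':\C_p\simeq\C$. If $\iota'$ agrees with $\iota$ on $\Qb$, the description above shows that $\iota'(\theta^{-k}\cM_\tau(\chi))$ does not depend on $\iota'$. Hence $\theta^{-k}\cM_\tau(\chi)$ is algebraic.

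The second theorem of \cite{LZZ} expresses the product of the logarithmic periods of $f_1$ over $Y^+$ and of $f_2$ over $Y^-$ as $\cM_\tau(\chi)e_\tau(\chi)^{-1}\alpha_\chi(f_1,f_2)$, times the pairing of the two weight functions $T_ty\mapsto\chi(t)$ and $T_tT_jy\mapsto\chi^{-1}(t)$. That pairing is $\chi(t_\tau)^{-1}$, where $\bar y=T_{t_\tau}T_jy$. Taking $f_1=f$ and $f_2=f\circ T_j^{-1}$, and using \eqref{eq:minus}, we get (iii).
\end{proof}

\subsection{Factorization}
In this subsection $\cL_\Sigma$ is taken on the family of $\lambda$, and $\cL_\Psi$ on the family of $\lambda'$. Both are nonzero, by Lemma \ref{lem:sign}(ii) and Proposition \ref{prop:katz}.

\begin{prop}\label{prop:key}
There is a monomial $u$, depending on $\tau$, such that for all finite order characters $\nu$ of $\Gamma$ and all $f\in\pi$,
\begin{equation}\label{eq:key}
\big(\log^A_\tau P_{\chi_0\nu}(f)\big)^2=u(\nu)\,\beta_{\chi_0\nu}(f)\,L(\hf,\lambda'\nu^{-1})\,\frac{\cL_\Sigma(\lambda\nu)}{E_\Sigma(\lambda\nu)} .
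\end{equation}
\end{prop}

\begin{proof}
Let $\chi=\chi_0\nu\xi^n$ have weight $k\ge1$. Then $\psi\chi$ has type $(\Sigma,(k-1)\tau)$ and $\psi\chi^{-1}$ has type $(\Psi,k\bar\tau)$. The factorials in \eqref{eq:katz} multiply to $k!\,(k-1)!$, and
\[
E_\Sigma(\psi\chi)E_\Psi(\psi\chi^{-1})=e_\tau(\chi)E'(\chi),\qquad
E'(\chi)=\prod_{w\in\Sigma_p\cap\Psi_p}e\big((\psi\chi)_{\bar w}\big)e\big((\psi\chi^{-1})_{\bar w}\big).
\]
Comparing with Proposition \ref{prop:lzz}(ii), we find a monomial $u_1$ and $b_1\in\C_p^\times$, both independent of $\nu$ and $n$, such that
\begin{equation}\label{eq:factor}
\cL_\Sigma(\psi\chi)\,\cL_\Psi(\psi\chi^{-1})=u_1(\chi)\,b_1^k\,E'(\chi)\,\cM_\tau(\chi).
\end{equation}
At the primes occurring in $E'$, the character $\xi$ is unramified and equal to its avatar. So every factor in \eqref{eq:factor} other than $b_1^k$ is $p$-adically continuous in $n\ge0$.

We claim that $|b_1|=1$. Choose $\nu$ such that the left side is nonzero at $n=0$. It is then nonzero at some $n_0\ge1$. Along $n=n_0+p^m$, every factor other than $b_1^k$ has nonzero and eventually constant absolute value, while $k\to\infty$. This proves the claim.

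Now let $\nu$ be arbitrary and take $n=m!$ with $m\to\infty$. Since $b_1$ is a unit of $\cO_{\C_p}$, we have $b_1^k\to1$. So \eqref{eq:factor} also holds for $n=k=0$. Insert it in Proposition \ref{prop:lzz}(iii), and evaluate $\cL_\Psi(\lambda'\nu^{-1})$ by \eqref{eq:katz}.
\end{proof}

\section{Rubin's formula}\label{sec:rubin}

The next lemma is of a kind that goes back to Bertrand; see \cite{BSW} for related results.

\begin{lem}\label{lem:trans}
Let $B$ be attached to a self-dual character of type $\Psi$, and let $\tau\in\bar\Psi$. Then $\log_{\omega_\tau}$ is injective on $B(K)_\Q\otimes_N\Qb$.
\end{lem}

\begin{proof}
A nonzero element $Q$ lies in $B(K)_\Q\otimes_NN'$ for some number field $N'$. Up to a multiple it is a point of infinite order on $B'=B\otimes_NN'$, and $\log_{\omega_\tau}(Q)$ is its logarithm along an $N'$-eigendifferential $\omega'\ne0$. Suppose this vanishes. By the $p$-adic analytic subgroup theorem \cite{Ma,FP}, $\omega'$ vanishes on a nonzero abelian subvariety of $B'$ over $\Qb$. It then vanishes on the sum of the $N'$-translates of that subvariety. This sum is all of $B'$, since $H_1(B',\Q)$ is a line over $N'$. This is a contradiction.
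\end{proof}

\begin{lem}\label{lem:point}
In the setting of \S\ref{subsec:setup}, let $\chi$ be admissible of finite order, let $B$ be attached to $\psi\chi$, and let $\tau\in\bar\Psi$. For $f\in\pi$ there is $Q\in B(K)_\Q\otimes_N\Qb$ with $\log_\tau^AP_\chi(f)=\log_{\omega_\tau}(Q)$. This number is zero only if $\kappa_\chi(f)=0$.
\end{lem}

\begin{proof}
Let $H/K$ be cut out by $\chi$, and put $A'=\mathrm{Res}_{H/K}A$. By Faltings' theorem,
\[
\Hom^0_K(A',B)\otimes_N\C_p=\Hom_{G_K}(V_pA',V(\psi\chi)).
\]
The projection $V_pA'\to V_A\otimes\chi^{-1}\to V(\psi\chi)$ spans an eigenspace of $M[\Gal(H/K)]$ in this space. A nonzero multiple of it is therefore an element $\varphi\in\Hom^0_K(A',B)\otimes_N\Qb$. The pullback $\varphi^*\omega_\tau$ is algebraic and lies in the corresponding eigenline of differentials. It is nonzero because $V(\psi\chi)$ has weight $1$ at $\tau$. After scaling $\varphi$ by $\Qb^\times$, the point $Q=\varphi(P_\chi(f))$ has the required logarithm. Its Kummer class is a nonzero multiple of $\kappa_\chi(f)$, so the last assertion follows from Lemma \ref{lem:trans}.
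\end{proof}

\begin{thm}\label{thm:rubin}
Let $\Psi$ and $\Sigma=\Psi^\tau$ be $p$-ordinary, and let $\lambda$ be self-dual of type $\Psi$. Then $\cL_\Sigma(\lambda)\ne0$ if and only if $\mathrm{ord}_{s=1/2}L(s,\lambda)=1$. Moreover $\cL_\Sigma(\lambda)=\Omega_\Sigma^{\Sigma-2\tau}\log_{\omega_\tau}(Q)^2$ for some $Q\in B(K)_\Q\otimes_N\Qb$.
\end{thm}

\begin{proof}
Since both types are $p$-ordinary, $\tau$ induces a prime of degree one. If $\epsilon(\lambda)=+1$, then $\Sigma$ is odd, $\cL_\Sigma=0$, and the order of $L(s,\lambda)$ is even. So assume $\epsilon(\lambda)=-1$. Proposition \ref{prop:katz} shows that $L(\hf,\lambda'\nu^{-2})\ne0$ for some $\nu$ of finite order; here we use that $p$ is odd. Replacing $\chi_0$ by $\chi_0\nu$, and $\psi$ accordingly, we may assume that $L(\hf,\lambda')\ne0$. Write $\chi=\chi_0$ and choose $f$ with $\beta_\chi(f)\ne0$.

\textbf{Step 1.} \textit{Nonvanishing.} By the Gross--Zagier formula \cite[Theorem 1.2]{YZZ} and the positivity of the N\'eron--Tate height, $P_\chi(f)\ne0$ if and only if $L'(\hf,\lambda)\ne0$. By \eqref{eq:key} and Lemmas \ref{lem:kummer} and \ref{lem:point}, $\cL_\Sigma(\lambda)\ne0$ if and only if $\kappa_\chi(f)\ne0$. It remains to see that the other component of the Kummer class of $P_\chi(f)$, the one with coefficients in $\hat\lambda'$, is zero.

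An element of $G_F\setminus G_K$ carries $y$ into $Y^-$. By \eqref{eq:minus} it carries $P_\chi(f)$ to a nonzero multiple of $P_{\chi^{-1}}(f\circ T_j)$, and the component in question to a nonzero multiple of $\kappa_{\chi^{-1}}(f\circ T_j)$. For $n\ge1$, the value $\cM_\tau(\chi^{-1}\xi^n)$ contains the factor $L(\hf,\lambda\xi^{-n})$, which vanishes because $\lambda\xi^{-n}$ has root number $-1$. By continuity $\cM_\tau(\chi^{-1})=0$. Proposition \ref{prop:lzz}(iii) and Lemma \ref{lem:point} now give $\kappa_{\chi^{-1}}(f\circ T_j)=0$, as required.

\textbf{Step 2.} \textit{The period.} If $\cL_\Sigma(\lambda)=0$, take $Q=0$. Otherwise the left side of \eqref{eq:factor} is nonzero at $\chi\xi^n$ for infinitely many $n\ge1$. For these $n$, the algebraicity statements in Propositions \ref{prop:katz} and \ref{prop:lzz}(ii) give
\[
u_1(\chi)\,b_2^n\in\Omega_\Sigma^{\Sigma-2\tau}\,\Omega_\Psi^\Psi\,\Qb^\times
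\]
with $b_2\in\C_p^\times$ independent of $n$. Two values of $n$ show that $b_2$ is algebraic, so $u_1(\chi)$ itself lies in this coset. We also know that $\cL_\Psi(\lambda')\in\Omega_\Psi^\Psi\,\Qb^\times$ and $\cM_\tau(\chi)\in\Qb^\times\cdot(\log^A_\tau P_\chi(f))^2$. Hence \eqref{eq:factor} at $n=0$ yields
\[
\cL_\Sigma(\lambda)\in\Qb^\times\cdot\Omega_\Sigma^{\Sigma-2\tau}\big(\log_\tau^AP_\chi(f)\big)^2.
\]
Apply Lemma \ref{lem:point} and rescale $Q$.
\end{proof}

\section{Interlude: Minors of a Lagrangian}\label{sec:linear}

This section collects standard facts from the theory of pure spinors \cite{Ch}. For the use of such orthogonal structures in the study of Selmer groups, see \cite{MR,PoR}.

Let $k$ be a field of characteristic zero, and choose $g_\sigma=g_{\bar\sigma}\in k^\times$ for $\sigma\in I$. Equip $k^I$ with the symmetric form
\begin{equation}\label{eq:form}
\langle x,x'\rangle=\sum_{\sigma\in I}g_\sigma x_\sigma x'_{\bar\sigma}.
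\end{equation}
Let $W\subset k^I$ be a Lagrangian, that is, $W=W^\perp$. For a basis $x_1,\dots,x_d$ of $W$, put $D_\Sigma=\det(x_{i,\sigma})_{i\le d,\,\sigma\in\Sigma}$. We order the columns by a fixed ordering of the embeddings of $F$. A change of basis multiplies all the $D_\Sigma$ by one nonzero scalar. Write $g_J=\prod_{\tau\in J}g_\tau$.

\begin{lem}\label{lem:linear}
\begin{enumerate}
\item[(i)] Some $D_\Sigma$ is nonzero.
\item[(ii)] Suppose that $x_1,\dots,x_r$ have zero coordinates at $\Psi$. Let $\mathsf M$ be the matrix $(x_{i,\bar\tau})_{i>r,\,\tau\in\bar\Psi}$. There is $a\in k$ such that, for every matrix $Z=(Z_{i\tau})_{i\le r,\,\tau\in\bar\Psi}$ over a commutative $k$-algebra,
\begin{equation}\label{eq:dual}
\det\begin{pmatrix}Z\\ \mathsf M\end{pmatrix}=a\cdot\det\Big(\sum_{\tau\in\bar\Psi}g_\tau Z_{i\tau}x_{j,\tau}\Big)_{i,j\le r}.
\end{equation}
For every $J\subseteq\bar\Psi$ with $|J|=r$ we have $D_{\Psi^J}=a\,g_J\det(x_{i,\tau})^2_{i\le r,\,\tau\in J}$.
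\item[(iii)] Suppose $D_\Psi\ne0$. For $\tau\in\bar\Psi$, let $x^\tau\in W$ have coordinate $g_\tau^{-1}$ at $\bar\tau$ and $0$ at the other elements of $\Psi$. Then $\mathsf a=(x^\tau_{\tau'})_{\tau,\tau'\in\bar\Psi}$ is skew-symmetric, and $D_{\Psi^J}=D_\Psi\,g_J\det(\mathsf a_J)$ for all $J$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We need a span of $d$ coordinate lines, no two of them conjugate, that meets $W$ trivially. Two conjugate lines cannot both lie in $W$, so choose a coordinate line $\ell\not\subset W$. Then $W\cap\ell^\perp$ embeds in $\ell^\perp/\ell$ as a Lagrangian, and we conclude by induction on $d$.

(ii) Both sides of \eqref{eq:dual} are alternating $r$-forms in the rows of $Z$. Both factor through the quotient of $k^d$ by the rows of $\mathsf M$; for the right side this is the isotropy of $W$. The determinant on the right is a nonzero form, since $x_1,\dots,x_r$ are independent. If $\mathsf M$ has rank $d-r$, the quotient has dimension $r$ and the two forms are proportional. Otherwise the left side vanishes and we take $a=0$.

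Now put $Z_{i\tau}=x_{i,\tau}$ for $\tau\in J$, and $Z_{i\tau}=0$ otherwise. The matrix defining $D_{\Psi^J}$ is block triangular, with the same diagonal blocks as the matrix on the left of \eqref{eq:dual}. This gives the second formula.

(iii) We have $0=\langle x^\tau,x^{\tau'}\rangle=x^\tau_{\tau'}+x^{\tau'}_\tau$. The formula for $D_{\Psi^J}$ is read off in the basis $(x^\tau)$.
\end{proof}

\section{The zeta element}\label{sec:zeta}

From now on $p$ splits completely in $K$. We identify $I$ with the set of primes above $p$, so that $K_\sigma=\Q_p$.

\subsection{Cohomology and Coleman maps}\label{subsec:coleman}
Fix a family $\cX$. Let $S$ consist of the places dividing $p\infty$ and the conductor, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Put $\Lambda=\cO[[\Gamma]][1/p]$, with $\cO$ finite over $\Z_p$ and large enough. Let $\bV=\Lambda\mathbf e$ be the rank one representation of $G_S$ that specializes to $V(\lambda)$ at each $\lambda\in\cX$, and put $\bH=H^1(G_S,\bV)$.

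Let $\lambda\in\cX$ be a Hecke character and $V=V(\lambda)$. Since $V$ is pure of weight $-1$, its restriction to a decomposition group is neither trivial nor cyclotomic. So all its local cohomology vanishes away from $p$. At $\sigma\in I$ only $H^1(K_\sigma,V)$ survives, and it is a line. The representation $\mathrm{Ind}_K^FV$ has cyclotomic determinant. Cup product therefore defines a nondegenerate \emph{symmetric} form on $\bigoplus_\sigma H^1(K_\sigma,V)$, under which the line at $\sigma$ pairs only with the line at $\bar\sigma$. By Poitou--Tate duality, the image $W_\lambda$ of $H^1(G_S,V)$ is a Lagrangian. If $\lambda$ has type $\Psi$, then $\Sel(\lambda)$ consists of the global classes that vanish at all $\sigma\in\Psi$.

For $\lambda$ of type $\Psi$, the Bloch--Kato logarithm at $\tau\in\bar\Psi$ and the dual exponential at $\sigma\in\Psi$ take values in $D_{\rm dR}(V)$. Let $\log_\tau$ and $\exp^*_\sigma$ be their coefficients in $\C_p$ with respect to $t^{-1}\otimes\mathbf e$ and $1\otimes\mathbf e$, where $t$ is Fontaine's period of the cyclotomic character.

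We use the two-variable Coleman map of Yager \cite{Ya}, or equivalently Kato's local $\varepsilon$-isomorphism in rank one; see \cite{Ve,LZ}. It provides $\Lambda$-linear maps $\Col_\sigma:H^1(K_\sigma,\bV)\to\cQ$ whose values are regular at every Hecke character in $\cX$. At $\lambda$ of type $\Psi$ they induce the isomorphisms
\begin{equation}\label{eq:col}
\Col_\tau=\pm\gamma(\lambda_{\bar\tau})\log_\tau\quad(\tau\in\bar\Psi),\qquad
\Col_\sigma=\pm\gamma(\lambda_{\bar\sigma})\exp^*_\sigma\quad(\sigma\in\Psi),
\end{equation}
with signs that depend only on the embedding and on $\Psi$. We use these maps as coordinates.

\begin{lem}\label{lem:lag}
In the coordinates $(\Col_\sigma)$ the cup product is the form \eqref{eq:form}, for certain monomials $g_\sigma$. The image $\mathbf W$ of $\cQ\otimes\bH$ in $\cQ^I$ is a Lagrangian, and it specializes to $W_\lambda$ for generic $\lambda$ of any given type.
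\end{lem}

\begin{proof}
Define $g_\sigma\in\cQ$ by $\langle x,x'\rangle=g_\sigma\Col_\sigma(x)\Col_{\bar\sigma}(x')$ for local classes $x$ at $\sigma$ and $x'$ at $\bar\sigma$. Fix a type $\Psi$ containing $\bar\sigma$. The dual exponential is the transpose of the exponential, and $\gamma(\mu)\gamma(\mu^{-1})=\mu(-1)$. Moreover the identification of $\bV$ at $\bar\sigma$ with $\bV^*(1)$ at $\sigma$ matches the bases up to a constant and a value of the character $\bV$, which is a monomial. So \eqref{eq:col} shows that $g_\sigma$ agrees with a monomial at all characters of type $\Psi$, and hence equals it.

The complex $R\Gamma(G_S,\bV)$ is perfect and commutes with specialization \cite{Ne}. Since $H^0(G_S,V(\lambda))=0$, near each Hecke character it is represented by free modules in degrees $1$ and $2$. Thus $\bH$ is locally free and commutes with specialization at every Hecke character where $H^2(G_S,\bV)$ is locally free. This holds generically, and the localization map has generically constant rank. The assertions about $\mathbf W$ now follow from those about $W_\lambda$.
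\end{proof}

\subsection{Chaining the CM types}

\begin{prop}\label{prop:vector}
Let $\Psi$ be odd. There are monomials $u_\tau$, for $\tau\in\bar\Psi$, such that for generic $\lambda$ of type $\Psi$ we can find $v\in\Sel(\lambda)$ and $m\in\C_p^\times$ with
\[
\Col_\tau(v)^2=m\cdot u_\tau(\lambda)\,\cL_{\Psi^\tau}(\lambda)\ne0\qquad\text{for all }\tau\in\bar\Psi .
\]
\end{prop}

\begin{proof}
Fix $\lambda_1\in\cX$ of type $\Psi$ and apply \S\ref{subsec:setup} to it. The data $\chi_0$, $\lambda_1'$, $A$ and $y$ do not involve $\tau$. Write $\lambda=\lambda_1\nu$ and $\chi=\chi_0\nu$. By Proposition \ref{prop:katz}, for generic $\lambda$ we have $L(\hf,\lambda_1'\nu^{-1})\ne0$, and $\cL_{\Psi^\tau}(\lambda)\ne0$ for all $\tau$. Choose $f$ with $\beta_\chi(f)\ne0$, and put $v=\kappa_\chi(f)$.

Identify $V(\lambda)$ with $V(\psi)\otimes\chi^{-1}$ by means of a fixed basis of $V(\psi)\subset V_A$. The Bloch--Kato logarithm of a Kummer class is the usual logarithm. So $\log_\tau(v)$ is $\log^A_\tau P_\chi(f)$ times a nonzero Hodge--Tate period of $A$, which does not depend on $\nu$. By \eqref{eq:col}, \eqref{eq:key} and \eqref{eq:Eratio}, there is a monomial $u_\tau$ with
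\[
\Col_\tau(v)^2=\gamma(\lambda_{\bar\tau})^2\log_\tau(v)^2
=u_\tau(\lambda)\,\frac{\beta_\chi(f)\,L(\hf,\lambda_1'\nu^{-1})}{E_\Psi(\lambda)}\;\cL_{\Psi^\tau}(\lambda).
\]
Here we used that $\lambda_\tau(-1)$ does not depend on $\nu$, as $p$ is odd. The fraction is nonzero and independent of $\tau$, and we take it for $m$.
\end{proof}

\begin{thm}\label{thm:zeta}
There is $\mathbf z\in\cQ\otimes\bigwedge^d\bH$ with $\Col_\Sigma(\mathbf z)\doteq\cL_\Sigma$ for all $\Sigma$. If $\Psi$ is even, there is a skew-symmetric matrix $\mathbf a$ over $\cQ$ with $\cL_{\Psi^J}\doteq\cL_\Psi\det(\mathbf a_J)$ for all $J\subseteq\bar\Psi$.
\end{thm}

\begin{proof}
Choose $\mathbf x_1,\dots,\mathbf x_d\in\bH$ mapping to a basis of $\mathbf W$, and put $D_\Sigma=\Col_\Sigma(\mathbf x_1\wedge\dots\wedge\mathbf x_d)$.

Let $\Psi$ be odd and let $\lambda$ be generic of type $\Psi$. The $\mathbf x_i$ specialize to a basis of $W_\lambda$. The class $v$ of Proposition \ref{prop:vector} gives a nonzero vector of $W_\lambda$ with zero coordinates at $\Psi$. Hence $D_\Psi(\lambda)=0$, and so
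\begin{equation}\label{eq:odd}
D_\Psi=0=\cL_\Psi\qquad\text{for every odd }\Psi .
\end{equation}
Next apply Lemma \ref{lem:linear}(ii), with $r=1$, to a basis of $W_\lambda$ that begins with $v$. It gives a scalar $a'$, independent of $\tau$, such that
\[
D_{\Psi^\tau}(\lambda)=a'\,g_\tau(\lambda)\Col_\tau(v)^2=a'm\cdot(g_\tau u_\tau\cL_{\Psi^\tau})(\lambda)
\]
for all $\tau\in\bar\Psi$. Therefore, for $\tau,\tau'\in\bar\Psi$, the identity
\[
D_{\Psi^\tau}\cdot g_{\tau'}u_{\tau'}\cL_{\Psi^{\tau'}}=D_{\Psi^{\tau'}}\cdot g_\tau u_\tau\cL_{\Psi^\tau}
\]
holds at generic $\lambda$ of type $\Psi$, and hence in $\cQ$.

Thus the quotients $D_\Sigma/\cL_\Sigma$ of two even types agree up to a monomial whenever the types differ in two places. Any two even types are joined by a chain of such steps. By Lemma \ref{lem:linear}(i) and \eqref{eq:odd}, some even $\Sigma_0$ has $D_{\Sigma_0}\ne0$. The element
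\[
\mathbf z=\frac{\cL_{\Sigma_0}}{D_{\Sigma_0}}\;\mathbf x_1\wedge\dots\wedge\mathbf x_d
\]
then has the required property for every even type, and by \eqref{eq:odd} for every odd type. In particular $D_\Psi\ne0$ for every even $\Psi$, and the last assertion is Lemma \ref{lem:linear}(iii) applied to $\mathbf W$.
\end{proof}

\section{The central values}\label{sec:values}

Let $\lambda\in\cX$ have type $\Psi$ and satisfy \eqref{eq:inj}, and put $V=V(\lambda)$. A global class that vanishes at every prime above $p$ lies in $\Sel(\lambda)$, and so is zero. Hence $H^1(G_S,V)\simeq W_\lambda$. The same holds for the conjugate representation $V^*(1)$, and Poitou--Tate duality gives $H^2(G_S,V)=0$. As in the proof of Lemma \ref{lem:lag}, it follows that $\bH$ is free of rank $d$ near $\lambda$, with fibre $H^1(G_S,V)$.

We can now define the remaining terms of Theorem \ref{thm:C}. For $y,y'\in\Sel(\lambda)$, lift $y$ to a section $\mathbf y$ of $\bH$ near $\lambda$. Its coordinates at $\Psi$ lie in $\fm$, and we put
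\begin{equation}\label{eq:height}
h(y,y')=\sum_{\tau\in\bar\Psi}g_\tau(\lambda)\,\Col_{\bar\tau}(\mathbf y)\,\Col_\tau(y')\ \in\ \fm/\fm^2 .
\end{equation}
This does not depend on the lift, because $W_\lambda$ is isotropic. Up to sign it is the usual description of the anticyclotomic height through derivatives of Iwasawa classes \cite[Chapter 11]{Ne}.

If $\Sel(\lambda)=0$, then for each $\tau\in\bar\Psi$ there is a unique class $c^\tau\in H^1(G_S,V)$ that vanishes at $\Psi\setminus\{\bar\tau\}$ and whose cup product with $H^1(K_\tau,V)$ is the functional $\log_\tau$. Put
\begin{equation}\label{eq:Amatrix}
A(\lambda)=\big(\log_{\tau'}(c^\tau)\big)_{\tau,\tau'\in\bar\Psi}.
\end{equation}

\begin{thm}\label{thm:values}
There are monomials $U_\Sigma$, depending only on $\cX$, $\Psi$ and $\Sigma$, for which assertions \textup{(i)--(iii)} of Theorem \ref{thm:C} hold at every $\lambda$ of type $\Psi$ satisfying \eqref{eq:inj}.
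\end{thm}

\begin{proof}
By Theorem \ref{thm:zeta} we can write $\cL_\Sigma=u_\Sigma\Col_\Sigma(\mathbf z)$ with monomials $u_\Sigma$. Multiplying $\mathbf z$ by a monomial, we may assume that $u_\Psi$ is the monomial in \eqref{eq:katz} for the type $\Psi$. For $\Sigma=\Psi^J$ put
\[
U_\Sigma=u_\Sigma\,g_J\prod_{\tau\in J}\lambda_\tau(-1).
\]
The last product is the same for all $\lambda\in\cX$ of type $\Psi$. By \eqref{eq:Eratio},
\begin{equation}\label{eq:U}
u_\Sigma(\lambda)\,g_J(\lambda)\prod_{\tau\in J}\gamma(\lambda_{\bar\tau})^2=U_\Sigma(\lambda)\frac{E_\Sigma(\lambda)}{E_\Psi(\lambda)} .
\end{equation}

Complete $y_1,\dots,y_r$ to a basis of $H^1(G_S,V)$, and lift it to a basis $\mathbf x_1,\dots,\mathbf x_d$ of $\bH$ over the local ring of analytic functions at $\lambda$. Let $D_\Sigma$ be the minors of this basis, and write $\mathbf z=\rho\cdot\mathbf x_1\wedge\dots\wedge\mathbf x_d$. Then
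\[
\cL_\Sigma=u_\Sigma\,\rho\,D_\Sigma\qquad\text{for all }\Sigma .
\]
By Lemma \ref{lem:linear}(i) some $D_\Sigma$ is nonzero at $\lambda$, so $\rho$ is regular at $\lambda$.

(i) The classes in $\Sel(\lambda)$ killed by $\log_\tau$ for all $\tau\in J$ form a space of dimension at least $r-|J|$, and they have zero coordinates at $\Sigma$. The matrix defining $D_\Sigma$ thus has corank at least $r-|J|$ at $\lambda$. Its determinant vanishes to at least that order.

(ii) Let $a$ be the scalar of Lemma \ref{lem:linear}(ii) for our basis of $W_\lambda$, and put $C(\lambda)=a\rho(\lambda)/E_\Psi(\lambda)$. For $|J|=r$, that lemma and \eqref{eq:col} give
\[
\cL_\Sigma(\lambda)=u_\Sigma(\lambda)\,\rho(\lambda)\,a\,g_J(\lambda)\prod_{\tau\in J}\gamma(\lambda_{\bar\tau})^2\cdot\det(\log_\tau y_i)^2 .
\]
By \eqref{eq:U} this is the first formula. For the second, the first $r$ rows of the matrix defining $D_\Psi$ have entries in $\fm$. Modulo $\fm^{r+1}$ we may therefore replace the other rows by their values at $\lambda$. Now \eqref{eq:dual}, with $Z_{i\tau}=\Col_{\bar\tau}(\mathbf x_i)$, gives $D_\Psi\equiv a\det(h(y_i,y_j))$ modulo $\fm^{r+1}$. Multiply by $u_\Psi\rho$.

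(iii) If $r=0$ then $D_\Psi(\lambda)\ne0$. The vector $x^\tau$ of Lemma \ref{lem:linear}(iii) pairs with $H^1(K_\tau,V)$ as the functional $\Col_\tau$. So $x^\tau=\pm\gamma(\lambda_{\bar\tau})c^\tau$, with the sign of \eqref{eq:col}. It follows that $A(\lambda)$ is skew-symmetric, and that
\[
\det(\mathsf a_J)=\prod_{\tau\in J}\gamma(\lambda_{\bar\tau})^2\cdot\det\big(A(\lambda)_J\big).
\]
By our normalization of $u_\Psi$ and by \eqref{eq:katz}, we have $\rho(\lambda)D_\Psi(\lambda)=E_\Psi(\lambda)L(\hf,\lambda)$. Lemma \ref{lem:linear}(iii) and \eqref{eq:U} then give
\[
\cL_\Sigma(\lambda)=u_\Sigma(\lambda)\,\rho(\lambda)D_\Psi(\lambda)\,g_J(\lambda)\det(\mathsf a_J)
=U_\Sigma(\lambda)E_\Sigma(\lambda)\,L(\hf,\lambda)\det\big(A(\lambda)_J\big).\qedhere
\]
\end{proof}

\end{document}
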